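\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Hc}{\mathcal H}
\newcommand{\D}{{\rm D}^\alpha}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Invariant Gibbs measures for 2D fNLS in the full range]
{Invariant Gibbs measures for the fractional cubic Schr\"odinger equation
on $\T^2$: the full range $\alpha>\frac32$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing Wick ordered cubic Schr\"odinger equation on
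$\T^2$ with dispersion $|k|^\alpha$ has a global flow preserving the Gibbs
measure for every $\frac32<\alpha<2$. The flow is the almost sure limit of the
Galerkin approximations. The exponent $\frac32$ is the threshold for the
convergence of the Wick ordered potential. The result was known for
$\alpha>\frac{29}{15}$ by work of Wang, Yue, Zhang and Zhao. Our proof uses no
random averaging operator. We join two truncations by a path of Hamiltonians
and control the linearized equation along this path by means of invariant
measures, a Gaussian rotation, and an elementary lattice count.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

This paper concerns the equation
\begin{equation}\label{fNLS}
 (i\partial_t-\D)u=\ :\!|u|^2u\!:\,,\qquad (t,x)\in\R\times\T^2,
\end{equation}
where $\T^2=(\R/2\pi\Z)^2$ and $\D$ is the Fourier multiplier with symbol
$\omega(k)=|k|^\alpha$. The initial data are distributed according to the Gibbs
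measure. They lie just below $H^{\frac\alpha2-1}$, whereas the scaling critical
space is $H^{1-\frac\alpha2}$.

Gibbs measures for Schr\"odinger equations were introduced by
Lebowitz--Rose--Speer \cite{LRS}. Bourgain proved their invariance on $\T$
\cite{B94} and, for \eqref{fNLS} with $\alpha=2$, on $\T^2$ \cite{B96}.
Deng--Nahmod--Yue treated higher powers on $\T^2$ with random averaging
operators \cite{DNY24}, and then developed the theory of random tensors
\cite{DNY22}. For the fractional equation on $\T$, the works of Sun--Tzvetkov
\cite{ST20,ST21} and Liang--Wang \cite{LW} cover all $\alpha>1$.

The closest earlier result is due to Wang, Yue, Zhang and Zhao \cite{WYZZ}.
They construct the Gibbs dynamics of \eqref{fNLS} for
$\frac{29}{15}<\alpha<2$, and we know of no later improvement. The measure
itself is defined for all $\alpha>\frac32$. They leave the optimal range open,
and observe that their counting estimates point heuristically to the threshold
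$\frac{14}9$. We obtain the whole range $\alpha>\frac32$.

\subsection{Setup and main results}

\subsubsection{Gibbs measure and Wick ordering}
We give $\T^2$ total measure one and write $u=\sum_ku_ke^{ik\cdot x}$. Put
$\lambda_k=1+|k|^\alpha$, and let $\mu$ be the law of
\[
 \xi=\sum_{k\in\Z^2}\lambda_k^{-1/2}g_ke^{ik\cdot x},
\]
where the $g_k$ are independent complex Gaussians with $\mathbb E|g_k|^2=1$.
It is carried by $\Hc=\bigcap_{\sigma<\alpha/2-1}H^\sigma(\T^2)$. Let $\Pi_n$
be the projection to $\jb k\le n$, and set
\begin{gather*}
 \sigma_n=\sum_{\jb k\le n}\lambda_k^{-1},\qquad
 X_n(u)=\|\Pi_nu\|_{L^2}^2-\sigma_n,\\
 G_n(u)=\frac12\int_{\T^2}\big(|\Pi_nu|^4-4\sigma_n|\Pi_nu|^2+2\sigma_n^2\big)dx .
\end{gather*}
The constant in $G_n$ is the one which matches the equation in this
normalization. We take the construction of the measure from
\cite[Proposition 1.1]{WYZZ}, which is the complex version of
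\cite[Theorem 1.2]{FP}.

\begin{prop}\label{Gibbs}
Let $\frac32<\alpha<2$. For every $p<\infty$, $G_n$ converges in $L^p(\mu)$ to
a limit $G$, and $e^{-G_n}\to e^{-G}$ in $L^p(\mu)$.
\end{prop}

The Gibbs measure is $d\rho=Z^{-1}e^{-G}d\mu$. It is equivalent to $\mu$. Let
$\Phi^n_tu_0$ denote the solution of the Galerkin system
\begin{equation}\label{Galerkin}
 (i\partial_t-\D)u=W_n(u):=\Pi_n\big(|\Pi_nu|^2\Pi_nu-2\sigma_n\Pi_nu\big),
 \qquad u(0)=\Pi_nu_0 .
\end{equation}

\subsubsection{Gauge transform}
Put $F_n(u)=W_n(u)-2X_n(u)\Pi_nu$, and let $\Psi^n_t$ be the flow of
\begin{equation}\label{gauged}
 (i\partial_t-\D)v=F_n(v).
\end{equation}
We do not truncate the data in \eqref{gauged}, so that the high modes follow
the linear flow $S(t)=e^{-it\D}$. Since $X_n$ is conserved,
\begin{equation}\label{gauge}
 \Phi^n_tu_0=e^{-2itX_n(u_0)}\,\Pi_n\Psi^n_tu_0 .
\end{equation}

\subsubsection{Main results}

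\begin{thm}\label{main}
Let $\frac32<\alpha<2$. There are $\delta_0>0$ and a rotation invariant Borel
set $\Sigma\subset\Hc$, with $\rho(\Sigma)=\mu(\Sigma)=1$, for which the
following hold.
\begin{enumerate}
\item[(i)] For $u_0\in\Sigma$, $T>0$ and $\sigma<\frac\alpha2-1$, the solutions
$\Phi^n_tu_0$ converge in $C([-T,T];H^\sigma)$ as $n\to\infty$ through the
integers. Call the limit $u(t)=\Phi_tu_0$.
\item[(ii)] $W_n(u)$ converges in $L^2_{\rm loc}(\R;H^{-2})$. With
$:\!|u|^2u\!:$ defined as this limit, $u$ solves \eqref{fNLS} in the sense of
distributions.
\item[(iii)] Each $\Phi_t$ is a Borel map of $\Sigma$ to itself,
$\Phi_0={\rm Id}$, and $\Phi_{t'}\circ\Phi_t=\Phi_{t+t'}$ for all $t,t'\in\R$.
\item[(iv)] $(\Phi_t)_\#\rho=\rho$ for all $t\in\R$.
\item[(v)] $X(u_0)=\lim X_n(u_0)$ exists, and
$e^{2itX(u_0)}u(t)-S(t)u_0\in C(\R;H^{\delta_0})$.
\end{enumerate}
\end{thm}

Parts (i)--(iv) are the conclusions of the global theorem of \cite{WYZZ}.

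\begin{rem}
The condition $\alpha>\frac32$ cannot be relaxed in this statement. Indeed,
$G_n$ is a homogeneous Wiener chaos of order four, and its variance is at least
$c\sum M^{6-4\alpha}$, summed over dyadic $M\le cn$. For $\alpha\le\frac32$ it
is therefore unbounded in probability, and the density defining $\rho$ does not
exist. See \cite[Section 4.2]{HKN} for the singularity of the corresponding
real-valued measures. We prove nothing about dynamics for such singular
measures.
\end{rem}

\begin{rem}
In their range, the authors of \cite{WYZZ} also prove uniqueness in a
structured class of solutions, and their local theory applies to the focusing
sign. We do not extend these two statements. Our solution is characterized as
the limit of the whole Galerkin sequence.
\end{rem}

\subsection{Main difficulties and ideas}

\subsubsection{Interpolating the cutoff}
Invariance describes each truncated solution at each time, but says nothing
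about the joint law of two of them. We therefore join the two Hamiltonians by a
segment and differentiate along it. The derivative solves the equation
linearized at a \emph{single} solution, which has an invariant measure of its
own. It remains to bound a linear operator and a forcing term.

The use of invariance to get a priori bounds, and from them the convergence of
truncations, goes back to Bourgain--Bulut \cite{BB1,BB2}. Controlling a flow by
the derivative of its vector field along an almost invariant measure is the
point of view of Ambrosio--Figalli \cite{AF}. Integration by parts in time
along stationary Galerkin flows also appears in Deya's recent paper \cite{Deya}
on the integrable one-dimensional equation.

\subsubsection{The linearized operator}
One integration by parts shows that the profile $S(-t)v(t)$ at frequency $K$ is
Lipschitz in time at scales above $K^{-1/2}$, in a probabilistic sense. We then
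freeze the profile on short intervals, where the operator becomes a Gaussian
random matrix. Time intervals depending on the frequency are familiar from
\cite{BGT,IKT}. The errors are summed as in the sewing lemma \cite{Gub}.

\subsubsection{The forcing term}
Here cancellation over times of order one is needed. The nonlinear part of the
solution is an odd function of the data. We rotate $\xi$ to $-\xi$ through an
independent copy, as in the Maurey--Pisier proof of Gaussian concentration
\cite{Pis}. This reduces the forcing term to the linearized operator and the
first Picard iterate.

\subsubsection{Fractional counting}
For the first iterate we need at most about $N^{9/2}$ resonant quadruples of
size $N$. At $\alpha=\frac32$ this is the volume of the resonant region. The
bound in \cite{WYZZ} is $N^{20/3-\alpha}$. We reach the exponent $\frac92$ by
a Weyl differencing on squares of side $N^{1/2}$, without number theory.

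\subsection{Notations and choice of parameters}

We fix $\alpha\in(\frac32,2)$ and an integer $T\ge1$, and put
\[
 I=[-T,T],\qquad \kappa=\alpha-\tfrac32,\qquad \delta=\kappa/40 .
\]
An exponent $b<\frac12$ with $1-2b\le\delta$, depending only on $\alpha$, is
fixed at the end of Subsection \ref{sec:op}. Constants depend only on $\alpha$
and $T$ unless indicated. The letters $K,L,M,N,Q$ denote dyadic numbers, and
$P_M=\Pi_M-\Pi_{M/2}$. The symbol $\ell_R$ stands for $(\log 2R)^C$, with $C$
changing from line to line. We write $z^+=z$ and $z^-=\bar z$. Throughout,
$\xi'$ is an independent copy of $\xi$.

For a random variable $Z$ and a number $A$, we write $Z\prec A$ if
\[
 \mathbb P(|Z|>RA)\le Ce^{-R^c}\quad\text{for all }R\ge1 .
\]
Equivalently, $\|Z\|_{L^p}\le Cp^CA$ for all $p\ge2$. Such bounds can be
multiplied. They can be summed and integrated when the constants are uniform.
Taking the maximum of $n$ variables costs a factor $\ell_n$. An event holds
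\emph{$N$-certainly} if its complement has probability $O(e^{-N^c})$.

Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:structure}
states the two main estimates. They are proved in Sections \ref{sec:count} and
\ref{sec:est}, and Theorem \ref{main} is deduced in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Gaussian polynomials and tensors}

By hypercontractivity \cite[Theorem I.22]{Simon}, a polynomial $Z$ of bounded
degree in the $g_k$, with values in a Hilbert space, satisfies
$\|Z\|\prec(\mathbb E\|Z\|^2)^{1/2}$. A Wick polynomial
$\sum h_{k_1\dots k_r}:\!\xi_{k_1}^\pm\cdots\xi^\pm_{k_r}\!:$ has second moment
$\lesssim\sum|h|^2\prod\lambda_{k_j}^{-1}$. We also have
\begin{equation}\label{conv}
 \sum_{k_1\pm k_2=m}(\lambda_{k_1}\lambda_{k_2})^{-1}\lesssim\jb m^{2-2\alpha},
 \qquad
 \sum_{k_1-k_2+k_3=k}(\lambda_{k_1}\lambda_{k_2}\lambda_{k_3})^{-1}
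 \lesssim\jb k^{4-3\alpha}.
\end{equation}
The part of the second sum in which some $|k_j|\gtrsim n$ is
$O(n^{4-3\alpha})$. Hence, for $n'\ge n$,
\begin{equation}\label{static}
 \|F_n(\xi)\|_{H^{-2}}\prec1,\quad
 \|F_{n'}(\xi)-F_n(\xi)\|_{H^{-2}}\prec n^{-1/4},\quad
 X_{n'}(\xi)-X_n(\xi)\prec n^{-1/2}.
\end{equation}

We need the quadratic case of the random tensor estimate
\cite[Proposition 4.14]{DNY22}. The following form is obtained by Gaussian
decoupling and two applications of the noncommutative Khintchine inequality;
see \cite{Kan}. We write $\|H\|_{A\to B}$ for the $\ell^2$ operator norm of a
tensor whose indices are split into the groups $A$ and $B$.

\begin{lem}\label{tensor}
Let $H_{jlxy}$ be deterministic, each index taking at most $n$ values. Let
$g'$ be either $g$ or an independent copy of $g$, and fix two signs. If $g'=g$
and the signs are opposite, assume that $H_{jjxy}=0$. Then
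\[
 \Big\|\sum_{j,l}H_{jlxy}\,g_j^\pm(g'_l)^\pm\Big\|_{x\to y}\prec\ell_n
 \max\big(\|H\|_{x\to jly},\|H\|_{jlx\to y},\|H\|_{jx\to ly},\|H\|_{lx\to jy}\big).
\]
\end{lem}

\subsection{Norms}

For an interval $J$ and $|\beta|<\frac12$, put
$\|w\|_{X_J^{\sigma,\beta}}=\|\mathbf 1_Jw\|_{H^\beta(\R;H^\sigma)}$. We apply
these norms to profiles $S(-t)v(t)$, so they are the usual Bourgain norms.
Indicators of intervals are uniformly bounded multipliers of $H^\beta(\R)$. If
$|J|\le1$, $t_0\in J$ and $\dot w=f$, then
\begin{equation}\label{Duhamel}
\begin{aligned}
 \|w\|_{C(J;H^\sigma)}&\le\|w(t_0)\|_{H^\sigma}
   +C|J|^{\frac12-b}\|f\|_{X_J^{\sigma,-b}},\\
 \|w\|_{X_J^{\sigma,b}}&\lesssim|J|^{\frac12-b}\|w(t_0)\|_{H^\sigma}
   +|J|^{1-2b}\|f\|_{X_J^{\sigma,-b}}.
\end{aligned}
\end{equation}
For $|J|=1$ this holds because a primitive of an element of $H^{-b}$ is locally
in $H^{1-b}$. The general case follows by scaling.

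\section{Structure of the solution}\label{sec:structure}

\subsection{The interpolated system}

Let $N$ be dyadic, let $N'\in[N,2N]$ be an integer, and let $\theta\in[0,1]$.
Consider
\begin{equation}\label{interp}
 (i\partial_t-\D)v=(1-\theta)F_N(v)+\theta F_{N'}(v).
\end{equation}
The mass $\|\Pi_{N'}v\|_{L^2}^2$ is conserved, so \eqref{interp} has a global
flow $\widetilde\Psi_t$. Every $\Psi^n_t$ is of this form. All estimates below
are uniform in $(N,N',\theta)$.

\begin{lem}\label{transfer}
For every Borel set $E$ and every $t\in\R$,
\[
 \mu(\widetilde\Psi_t^{-1}E)\le C\exp\big(-c\sqrt{\log(1/\mu(E))}\,\big).
\]
The same holds for $\widetilde\Psi_t\times{\rm Id}$ and $\mu\otimes\mu$. In
particular, composition with $\widetilde\Psi_t$ preserves bounds $Z\prec A$ and
$N$-certain events, with new constants.
\end{lem}

\begin{proof}
We have $F_n(v)_k=\partial(G_n-X_n^2)/\partial\bar v_k$. By Liouville's theorem
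and the conservation of energy and mass, the flow preserves the probability
measure $\widetilde\rho=\widetilde Z^{-1}e^{-V}\mu$, where
\[
 V=(1-\theta)(G_N-X_N^2)+\theta(G_{N'}-X_{N'}^2)+2X_{N'}^2 .
\]
This is a quartic polynomial, bounded in $L^2(\mu)$. Hence
$\widetilde Z\sim1$, once $e^{-V}$ is bounded in $L^2(\mu)$, and
$\mu(V>A)\lesssim e^{-c\sqrt A}$.

To bound $e^{-V}$, note that
\[
 -V\le-(1-\theta)G_N-\theta G_{N'}+Y,\qquad Y=(X_N^2-2X_{N'}^2)_+ .
\]
Put $d=X_{N'}-X_N$ and $\sigma=\sigma_{N'}$. Then $Y\le2d^2$, and both $d$ and
$X_N$ are at least $-\sigma$. If $|d|>4\sigma$, it follows that
$X_{N'}\ge|X_N|$ and $Y=0$. Thus $Y\le\min(8\sigma|d|,32\sigma^2)$. Now
$\sigma d$ is a combination of the independent variables $|g_k|^2-1$. Its
coefficients are $O(N^{2-2\alpha})$ and its variance is $O(N^{6-4\alpha})$.
Therefore $e^Y$ is bounded in every $L^p(\mu)$, $p<\infty$. By Proposition
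\ref{Gibbs} and H\"older's inequality, $e^{-V}$ is bounded in $L^2(\mu)$.

It follows that $\widetilde\rho(E)\lesssim\mu(E)^{1/2}$, and that
\[
 \mu(\widetilde\Psi_t^{-1}E)\le\mu(V>A)+Ce^A\widetilde\rho(E)
 \lesssim e^{-c\sqrt A}+e^A\mu(E)^{1/2}.
\]
Take $A=\frac14\log(1/\mu(E))$. The proof for the product is the same.
\end{proof}

We pass to the profile $a(t)=S(-t)\widetilde\Psi_t\xi$. Since $S(t)$ preserves
$\mu$, every bound $Z(\xi)\prec A$ gives $Z(a(t))\prec A$. In particular,
\eqref{static} and the equation imply
\begin{equation}\label{aH}
 \|a\|_{C(I;H^{-2})}\prec1 .
\end{equation}
Let
\begin{gather*}
 \Sc=\{(k_1,k_2,k_3,k_4):k_1-k_2+k_3-k_4=0,\ k_2\ne k_1,k_3\},\\
 \Omega=\omega(k_1)-\omega(k_2)+\omega(k_3)-\omega(k_4),\\
 \Lambda_t(f^1,f^2,f^3,f^4)=\sum_{\Sc}e^{-it\Omega}
 f^1_{k_1}\overline{f^2_{k_2}}f^3_{k_3}\overline{f^4_{k_4}}
 -\sum_kf^1_k\overline{f^2_k}f^3_k\overline{f^4_k}.
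\end{gather*}
We call the last sum the diagonal part. Define a symmetric, real trilinear map
$\F^n=\F^n_t$ by
\[
 \jb{\F_t^n(f^1,f^2,f^3),\psi}=-\frac i6\sum_{\pi\in\mathfrak S_3}
 \Lambda_t(\Pi_nf^{\pi(1)},\Pi_nf^{\pi(2)},\Pi_nf^{\pi(3)},\Pi_n\psi).
\]
With $\F=(1-\theta)\F^N+\theta\F^{N'}$ and $\F^\Delta=\F^{N'}-\F^N$, the
profile solves
\begin{equation}\label{profile}
 \dot a=\F(a,a,a),\qquad a(0)=\xi .
\end{equation}

\subsection{The a priori bounds}

Let $J$ be an interval and $f,f'\in C(J;H^{-2})$. Place $P_{M_1}\Pi_nf$ and
$P_{M_2}\Pi_nf'$ in two of the first three slots of $\int_J\Lambda_t\,dt$. The
other two slots give a form on $H^b(\R;L^2)\times H^b(\R;L^2)$. Let
$\Gamma_{M,J}(f,f')$ be the maximum of its norm over all placements, all
integers $n\le M$, and all $M_1,M_2$ with $\max(M_1,M_2)=M$. Put
\[
 \Gamma_J(f,f')=\max\big(1,\ \sup_MM^{3\delta}\Gamma_{M,J}(f,f')\big).
\]
Then $\Gamma_{J'}\lesssim\Gamma_J$ for $J'\subset J$. The forms are bounded even
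on $L^2_{t,x}\times L^2_{t,x}$, with norm at most
\begin{equation}\label{trivial}
 CM^C\|f\|_{C(J;H^{-2})}\|f'\|_{C(J;H^{-2})}.
\end{equation}

\begin{lem}\label{det}
For $J\subset I$ and $\sigma\in\{0,\delta\}$,
\begin{align}
 \|\F(f,f',w)\|_{X_J^{\sigma,-b}}&\lesssim\Gamma_J(f,f')\|w\|_{X_J^{\sigma,b}},
 \label{map1}\\
 \|\F^\Delta(f,f',w)\|_{X_J^{0,-b}}&\lesssim
 N^{-\delta}\Gamma_J(f,f')\|w\|_{X_J^{\delta,b}}.\label{map2}
\end{align}
If $w=\Pi_{N'}w$ solves $\dot w=3\F(f,f,w)+e$ on $I$, then
\begin{equation}\label{linear}
 \|w\|_{C(I;L^2)}\le\exp\big(C\Gamma_I(f,f)^C\big)
 \big(\|w(0)\|_{L^2}+\|e\|_{X_I^{0,-b}}\big).
\end{equation}
\end{lem}

\begin{proof}
There are $O(\log2M)$ pieces of scale $M$. Each changes the modulus of the
frequency of $w$ by at most $2M$. By a Littlewood--Paley decomposition, its norm
at regularity $\sigma$ is $\lesssim M^\sigma\Gamma_{M,J}$. Summation gives
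\eqref{map1}. In \eqref{map2}, the pieces with $M\ge N/8$ gain $N^{-\delta}$.
The other pieces vanish on $\Pi_{N/2}w$, which gives the same gain.

For \eqref{linear}, split $I$ into intervals $J$ with
$|J|^{1-2b}\Gamma_I(f,f)$ equal to a small constant, or less. By
\eqref{Duhamel} and \eqref{map1}, on each of them
$\|w\|_{C(J;L^2)}\lesssim\|w(t_0)\|_{L^2}+\|e\|_{X^{0,-b}_I}$. Iterate this
bound $O(\Gamma_I^{1/(1-2b)})$ times.
\end{proof}

The two main estimates are as follows. We regard $\xi$ and $\xi'$ as constant
paths.

\begin{prop}[Linearized operator]\label{op}
Let $J\subset I$, and let $(f,f')$ be one of the pairs $(a,a)$, $(a,\xi')$,
$(\xi,\xi')$. Then $\Gamma_{M,J}(f,f')\prec M^{-4\delta}$. In particular,
$\Gamma_J(f,f')\prec1$.
\end{prop}

\begin{prop}[Forcing term]\label{forcing}
$\|\F^\Delta(a,a,a)\|_{X_I^{0,-b}}\prec N^{-\delta/2}$.
\end{prop}

We will need $\Gamma$ to stay bounded along a whole family of solutions. The
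next lemma is a consequence of Proposition \ref{op}.

\begin{lem}\label{variation}
Let $y\mapsto a_y\in C(J;H^{-2})$ be a random $C^1$ family on a compact
interval. Suppose that each $a_y$ solves an equation \eqref{profile} with data
of law $\mu$. Then $\Gamma(y)=\Gamma_J(a_y,a_y)$ is almost surely absolutely
continuous, and
\[
 |\partial_y\Gamma|\le A_y\|\partial_ya_y\|_{C(J;H^{-2})},
\]
where $A_y\ge1$ is a function of $a_y$ and $A_y\prec1$.
\end{lem}

\begin{proof}
By \eqref{trivial}, the function $\max(1,M^{3\delta}\Gamma_{M,J}(a_y,a_y))$ is
Lipschitz in $y$. Its derivative is at most
$A_{y,M}\|\partial_ya_y\|_{C(J;H^{-2})}$, where
\[
 A_{y,M}=CM^C\|a_y\|_{C(J;H^{-2})}
 \mathbf 1\{M^{3\delta}\Gamma_{M,J}(a_y,a_y)\ge1\}.
\]
The indicator vanishes $M$-certainly by Proposition \ref{op}. Together with
\eqref{aH}, this gives $A_y:=1+\sum_MA_{y,M}\prec1$. So $A_y$ is almost surely
integrable in $y$, and we may take the supremum over $M$.
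\end{proof}

\section{Counting estimates}\label{sec:count}

\subsection{Two-vector counting}

For $m\in\Z^2$, let
\[
 \Theta^-_m(x)=\omega(x+m)-\omega(x),\qquad \Theta^+_m(x)=\omega(x)+\omega(m-x).
\]
We always assume $m\ne0$ for the minus sign. The case $h=1$ of the following
lemma is close to \cite[Section 4.1]{WYZZ}.

\begin{lem}\label{squares}
Let $1\le h\le R$, $\Delta>0$ and $\nu\in\R$. In a tiling of the plane by
squares of side $h$, the number of squares that meet
$\{|x|\le R:|\Theta^\pm_m(x)-\nu|\le\Delta\}$ is
\[
 \lesssim\ell_R\,\frac Rh\Big(1+\frac{\Delta(R+|m|)^{2-\alpha}}{h\jb m}\Big).
\]
\end{lem}

\begin{proof}
We use the elementary inequalities
\begin{align*}
 |\nabla\omega(x)-\nabla\omega(x')|&\lesssim|x-x'|(|x|+|x'|)^{\alpha-2},\\
 (\nabla\omega(x)-\nabla\omega(x'))\cdot(x-x')&\gtrsim
 |x-x'|^2(|x|+|x'|)^{\alpha-2}.
\end{align*}
For $\Theta^-_m$, discard the $O(1)$ squares within distance $10h$ of the
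origin. On each remaining square, $|x|+|m|\sim r$ for one of $O(\log2R)$ dyadic
numbers $r\lesssim R+|m|$. Fix $r$ and put $\gamma=|m|r^{\alpha-2}$. Then
$|\nabla\Theta^-_m|\lesssim\gamma$ on these squares, so they lie in
\[
 \{|x|\lesssim\min(r,R):\ |\Theta_m^-(x)-\nu|\le\Delta+Ch\gamma\}.
\]
On the disc $|x|\lesssim r$, the derivative of $\Theta^-_m$ in the direction of
$m$ is $\gtrsim\gamma$. Slicing parallel to $m$ shows that the set has area
$\lesssim R(h+\Delta/\gamma)$. Divide by $h^2$ and sum over $r$.

For $\Theta^+_m$, discard the squares within distance $10h$ of $m/2$. Group the
others according to $|x-m/2|\sim r$, and put $\gamma=r(r+|m|)^{\alpha-2}$. In
polar coordinates about $m/2$, these squares lie in a sector of aperture
$O(\min(1,R/r))$. There the gradient is $\lesssim\gamma$ and the radial
derivative is $\gtrsim\gamma$. Their total area is thus
$\lesssim\min(r,R)(h+\Delta/\gamma)$. Either $|m|\le4R$ and $r\lesssim R$, or
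$r\sim|m|$. In both cases there are $O(\log 2R)$ values of $r$, and
$\min(r,R)/\gamma\lesssim R(R+|m|)^{2-\alpha}/\jb m$.
\end{proof}

Put $\K_t(y)=\min(t,|y|^{-1})$, so that
$|\int_Je^{isy}ds|\le2\K_{|J|}(y)$. Apply Lemma \ref{squares} with $h=1$ and
dyadic $\Delta$ between $1/t$ and $R^2/t$. Since $2-\alpha<\frac12$, we get
\begin{equation}\label{two}
 \sum_{|k|\le R}\K_t(\Theta^\pm_m(k)-\nu)\lesssim
 \ell_R\,R\Big(t+\frac{(R+|m|)^{1/2}}{\jb m}\Big),\qquad 0<t\le1 .
\end{equation}

For two slots $j\ne l$, define the \emph{transfer} $m_{jl}$ to be $k_j-k_l$ if
$j$ and $l$ have different parity, and $k_j+k_l$ otherwise. On $\Sc$,
complementary pairs of slots have the same transfer up to sign. Moreover,
$m_{jl}\ne0$ when the parities differ. If the frequencies in the other two
slots are fixed, then $\Omega=\pm\Theta^\pm_m(k_j)+{\rm const}$ with
$m=\pm m_{jl}$. So \eqref{two} applies to the sum over $k_j$.

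\subsection{Four-vector counting}

\begin{lem}\label{four}
Let $N_1,N_2,N_3$ be dyadic with maximum $N$. For every $\nu\in\R$,
\[
 \#\{\Sc:\ |k_j|\le N_j\ (j\le3),\ |\Omega-\nu|\le1\}
 \lesssim\ell_N(N_1N_2N_3)^{3/2}.
\]
\end{lem}

\begin{proof}
Let $N\ge R\ge R'$ be the three sizes, and let $x,x'$ be the frequencies of
sizes $R,R'$. Fix $x,x'$ and count the third input by Lemma \ref{squares}. This
gives the bound
\[
 \ell_N\sum_{x,x'}N\Big(1+\frac{N^{1/2}}{\jb{x\pm x'}}\Big)
 \lesssim\ell_N\big(NR^2R'^2+N^{3/2}RR'^2\big),
\]
which suffices if $RR'\le N$. Assume now that $RR'>N$, so that $R>N^{1/2}$.

Pair $x'$ with the largest input, and $x$ with $k_4$. The transfer $m$ satisfies
$|m|\le2N$. Write $\Theta_m$ for the relevant function $\Theta^\pm_m$, and put
\[
 c_r(m,n)=\#\{x\in\Z^2:|x|\le r,\ n\le\Theta_m(x)<n+1\},\qquad n\in\Z .
\]
Since $\Theta_{-m}(x)=\Theta_m(-x)$, our count is at most
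\begin{equation}\label{pairs}
 \sum_m\ \sum_{|\pm n\pm n'-\nu|\le3}c_R(m,n)\,c_{R'}(m,n')
\end{equation}
for a fixed choice of signs. We claim that, for $r\le N$,
\begin{equation}\label{moment}
 \sum_{m,n}(c_r-1)_+^2\lesssim\ell_NN^{3/2}r^3,
 \quad\text{and}\quad
 \sum_{m,n}c_r^2\lesssim\ell_NN^{3/2}r^3\ \text{ if }r\ge N^{1/2}.
\end{equation}

For $h\le N^{1/2}$, let $D(r,h)$ be the number of triples $(m,x,y)$ with
$|x|,|y|\le r$, $0<|x-y|\le2h$ and $|\Theta_m(x)-\Theta_m(y)|\le1$. We count
$m$ first. Up to a translation of $m$ and an additive constant,
$\Theta_m(x)-\Theta_m(y)$ is the function $\Theta^-_{\pm(x-y)}$ of $m$. By Lemma
\ref{squares} there are $\lesssim\ell_NN^{3/2}/|x-y|$ choices of $m$. Thus
\[
 D(r,h)\lesssim\ell_NN^{3/2}r^2h .
\]
If $r\le N^{1/2}$, then $\sum(c_r-1)_+^2\le\sum c_r(c_r-1)\le D(r,r)$, as
required. If $r\ge N^{1/2}$, take $h=N^{1/2}$. By Lemma \ref{squares}, the
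points counted by $c_r(m,n)$ lie in $\lesssim\ell_Nr/h$ squares of side $h$.
Cauchy--Schwarz over these squares gives
\[
 \sum_{m,n}c_r^2\lesssim\ell_N\frac rh\big(N^2r^2+D(r,h)\big)
 \lesssim\ell_NN^{3/2}r^3 .
\]
This proves \eqref{moment}.

In \eqref{pairs}, write $c_{R'}=\mathbf 1_{c_{R'}>0}+(c_{R'}-1)_+$. By
Cauchy--Schwarz and \eqref{moment}, the second term contributes
$\lesssim\ell_N(NRR')^{3/2}$. For fixed $m$, the first term confines $n'$, and
hence $n$, to an interval of length $O(R'N^{\alpha-1})$. By Lemma
\ref{squares}, it contributes
\[
 \lesssim\ell_N\sum_{|m|\le2N}R\Big(1+\frac{R'N}{\jb m}\Big)
 \lesssim\ell_NN^2RR'\le\ell_N(NRR')^{3/2}.\qedhere
\]
\end{proof}

\section{Bilinear and trilinear estimates}\label{sec:est}

In this section all counting is done with the exponents of the case
$\alpha=\frac32$. The gain comes from
$\lambda_k^{-1/2}\sim\jb k^{-3/4-\kappa/2}$.

\subsection{Time increments}

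Put $r_K(t)=t+t^{1/2}K^{-1/4}$.

\begin{lem}\label{incr}
Let $\psi=P_K\psi$ be deterministic with $\|\psi\|_{L^2}=1$. For
$|t_1-t_0|\le1$,
\[
 \jb{a(t_0),\psi}\prec K^{-3/4-\kappa/4},\qquad
 \jb{a(t_1)-a(t_0),\psi}\prec K^{-3/4-\kappa/4}\,r_K(|t_1-t_0|).
\]
\end{lem}

\begin{proof}
The first bound follows from Lemma \ref{transfer}. For the second, let
$J=[t_0,t_1]$ and $t=|J|$, and integrate $\jb{\F_s(a,a,a),\psi}$ over $J$. The
diagonal part contributes $\prec tK^{-3\alpha/2}$. Write the rest as
$\sum_{M\gtrsim K}B^M_s(a(s))$, where $B^M_s$ collects the terms in which the
largest of $\jb{k_1},\jb{k_2},\jb{k_3}$ lies in $(M/2,M]$. We show that
\begin{equation}\label{BM}
 \int_JB^M_s(a(s))\,ds\prec\ell_MM^{-\kappa/2}K^{-3/4}\,t^{1/2}M^{-1/4}
 \qquad\text{if }t\le\tau:=M^{-1/2}.
\end{equation}
For $t>\tau$, we split $J$ into $O(t/\tau)$ intervals and obtain the bound
$\ell_MM^{-\kappa/2}K^{-3/4}t$. Summing over $M$ then proves the lemma.

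Define the polynomials
\[
 U_s(u)=\int_s^{t_1}B^M_{s'}(u)\,ds',\qquad
 H_s(u)=DU_s(u)[\F_s(u,u,u)] .
\]
Differentiating $U_s(a(s))$ gives
\[
 \int_JB^M_s(a(s))\,ds=U_{t_0}(a(t_0))+\int_JH_s(a(s))\,ds .
\]
Note that $t\le t^{1/2}M^{-1/4}$. By hypercontractivity and Lemma
\ref{transfer}, \eqref{BM} follows from
\begin{equation}\label{UH}
 \mathbb E|U_s(\xi)|^2\lesssim\ell_MM^{-\kappa}K^{-3/2}\,tM^{-1/2},\qquad
 \mathbb E|H_s(\xi)|^2\lesssim\ell_MM^{-\kappa}K^{-3/2}.
\end{equation}
Terms with different $k_4$ are orthogonal, by translation invariance of $\mu$.
So we may fix $k_4$ with $\jb{k_4}\sim K$. We also localize $k_1,k_2,k_3$
dyadically, at the cost of $\ell_M$. The coefficients of $U_s$ are
$O(\K_t(\Omega))$, and its monomials are Wick ordered since $k_2\ne k_1,k_3$.

\emph{Bound for $U_s$.} Let $M\ge R\ge R'$ be the three sizes, let $k_j$ be the
smallest input, and put $m=m_{j4}$, so that $|m|\lesssim M$. Use
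$\K_t^2\le t\K_\tau$, and sum over the middle input by \eqref{two}. This gives
\[
 \mathbb E|U_s|^2\lesssim\ell_M\,tM^{-\kappa}(MRR')^{-3/2}
 \sum_{|k_j|\le R'}\frac{RM^{1/2}}{\jb m}.
\]
Since $\sum\jb m^{-1}\lesssim R'^2/K$, the right side is
$\lesssim\ell_MtM^{-\kappa}M^{-1}K^{-1}$. This implies the first bound in
\eqref{UH}, because $K\lesssim M$.

\emph{Bound for $H_s$.} Here one input $\xi_{k_q}$ of $U_s$ is replaced by
$\F_s(\xi,\xi,\xi)_{k_q}$. The latter is a Wick ordered cubic with bounded
coefficients, plus a bounded multiple of $\xi_{k_q}$ coming from the diagonal
part. That multiple is covered by the bound for $U_s$. Let $k_j,k_l$ be the
other two inputs. By Wick's formula, the product with the cubic is a sum of
Wick polynomials with zero, one or two contractions.

With no contraction, \eqref{conv} replaces the weight $\lambda_{k_q}^{-1}$ in
the estimate of $U_s$ by $\jb{k_q}^{4-3\alpha}\lesssim M\lambda_{k_q}^{-1}$.
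This is acceptable, since $M\cdot tM^{-1/2}\le1$.

Suppose that $k_l$ is contracted, with $\jb{k_l}\sim R$, and put $m=m_{j4}$.
For fixed $k_j$, \eqref{two} and $\tau\lesssim\jb m^{-1/2}$ give
\begin{equation}\label{loop}
 \sum_{k_l}\lambda_{k_l}^{-1}\K_\tau(\Omega)\lesssim
 \ell_MR^{-\kappa}\jb m^{-1/2}.
\end{equation}
If this is the only contraction, the two remaining factors of the cubic have
transfer $\pm m$. By \eqref{conv}, the second moment is
\[
 \lesssim\ell_M\sum_{|k_j|\le M}\jb{k_j}^{-3/2}\jb m^{-2}
 \cdot\jb{k_j}^{-\kappa}R^{-2\kappa}\jb m^{-2\kappa}
 \lesssim\ell_MM^{-\kappa}K^{-3/2}.
\]
We used that $\max(\jb{k_j},R,\jb m)\gtrsim M$, as $k_q=\pm k_l\pm m$.

If $k_j$ is contracted as well, we are left with a multiple of $\xi_{k_4}$. By
\eqref{loop}, its $L^2$ norm is
\[
 \lesssim\ell_MK^{-3/4}\sum_{|k_j|\le M}\jb{k_j}^{-3/2}\jb m^{-1/2}
 \cdot K^{-\kappa/2}\jb{k_j}^{-\kappa}R^{-\kappa}
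 \lesssim\ell_MM^{-\kappa/2}K^{-3/4},
\]
because $\max(K,\jb{k_j},R)\gtrsim M$. This proves \eqref{UH}.
\end{proof}

\subsection{A bilinear estimate}

The next lemma uses only linear functionals of $f$. It therefore applies to the
increments in Lemma \ref{incr}. Let $\mathbf P_Q$ be the projection to
$Q\le\max(1,|m|_\infty)<2Q$. When it acts on a product with one conjugated
factor, we also remove the mode $m=0$.

\begin{lem}\label{bilinear}
Let $R\ge1$, and let $f=\Pi_Rf$ be random. Suppose that
$\jb{f,\psi}\prec AR^{-3/4}\|\psi\|_{L^2}$ for all deterministic $\psi$. If
$|J|=t\le1$, then
\[
 \sup_{\|w\|_{L^2}\le1}\big\|\mathbf P_Q\big(S(s)f\cdot(S(s)w)^\pm\big)
 \big\|_{L^2(J\times\T^2)}\prec\ell_RA\,(tB_R)^{1/2},
\]
where
\[
 B_R=\min\Big(R^{1/2},\ \frac Q{R^{1/2}}+\frac1{tQ}\Big).
\]
With $R^{1/2}$ in place of $B_R$, the bound holds without $\mathbf P_Q$.
\end{lem}

\begin{proof}
The supremum of a trigonometric polynomial of degree $R$ is controlled by its
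values at $O(R^2)$ points. Hence $\|S(s)f\|_{L^\infty}\prec\ell_RAR^{1/4}$,
which gives the bound with $R^{1/2}$. For the other bound we may assume
$Q\le R$. Write $f=\sum_\square f_\square$, where the $\square$ are frequency
squares of side $Q$. In the same way,
\[
 \max_\square\|S(s)f_\square\|_{L^\infty}\prec\ell_RAR^{-3/4}Q .
\]
Choose a Schwartz function $\eta$, adapted to $J$, with $|\eta|\ge1$ on $J$ and
with Fourier support in $[-1/t,1/t]$. Let
$Y_\square=\eta(s)\mathbf P_Q(S(s)f_\square\cdot(S(s)w)^\pm)$.

If the space-time Fourier transform of $Y_\square$ is nonzero at $(m,\nu)$,
then $\square$ meets a set as in Lemma \ref{squares}, with $\Delta=1/t$ and
$\jb m\sim Q$. This set does not depend on $\square$. So the Fourier supports
overlap at most
\[
 n_0\lesssim\ell_R\frac RQ\Big(1+\frac{R^{1/2}}{tQ^2}\Big)
\]
times. Only the frequencies of $w$ within $O(Q)$ of $\pm\square$ enter
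$Y_\square$. Therefore
\[
 \Big\|\sum_\square Y_\square\Big\|_{L^2}^2\le n_0\sum_\square\|Y_\square\|_{L^2}^2
 \lesssim n_0\int|\eta(s)|^2\max_\square\|S(s)f_\square\|_{L^\infty}^2ds .
\]
The right side does not involve $w$, and is $\prec\ell_Rn_0tA^2R^{-3/2}Q^2$.
\end{proof}

\subsection{The linearized operator}\label{sec:op}

\begin{proof}[Proof of Proposition \ref{op}]
Fix one of the forms in the definition of $\Gamma_{M,J}$. Call its two random
entries $f$ and $f'$, where $f$ has frequency $M$ and is in slot $j$, and $f'$
has frequency $L\le M$ and is in slot $l$. Let $p,q$ be the other slots. Both
$f$ and $f'$ satisfy the bounds of Lemma \ref{incr}.

For $\nu\in\R$, let $\mathcal T(\nu)$ be the norm of
$\int_Je^{i\nu s}\Lambda_s\,ds$ on test functions $w,\psi\in L^2(\T^2)$ that do
not depend on time. We first prove that
\begin{equation}\label{Tnu}
 \mathcal T(\nu)\prec\ell_{M\jb\nu}M^{-\kappa/4}.
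\end{equation}
The diagonal part has norm at most
$\int_J\max_k|f_k||f'_k|\,ds\prec\ell_MM^{-3/2}$, and we discard it.

\emph{Step 1: decomposition by transfer.} Let $Q(m)$ be the largest dyadic
number not exceeding $\min(M,\max(1,|m|_\infty))$. Split $\Sc$ into
$O(\log2M)$ pieces. On each piece, possibly after exchanging $p$ and $q$, we
have $Q(m_{jp})=Q$ and one of the conditions $Q(m_{jq})\ge Q$, $Q(m_{jq})>Q$.
Fix such a piece and put
\[
 \tau=\max\big(Q^{-1},\ \max(Q,L)^{-1/2}\big).
\]
For an interval $J'$ and fixed functions $\phi,\phi'$ of frequencies $M,L$, let
$\Xi_{J'}(\phi,\phi')$ be this piece of $\int_{J'}e^{i\nu s}\Lambda_s\,ds$. It
is a form in $(w,\psi)$.

The condition on $Q(m_{jq})$ removes a square of side $O(M)$, unless it is void
or impossible. Its indicator is therefore the Fourier transform of a measure on
$\T^2$ of total variation $\lesssim\ell_M$. The same is true of the conditions
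$m_{jq}\ne0$ and $m_{jl}\ne0$. So these conditions amount to an average of
translations of the four functions. What remains is the integral of a product
of two bilinear expressions, in the slots $(j,p)$ and $(l,q)$, both restricted
to $Q(m)=Q$. By Cauchy--Schwarz, $\|\Xi_{J'}(\phi,\phi')\|$ is at most $\ell_M$
times the product of the two suprema in Lemma \ref{bilinear}, formed with $\phi$
and $\phi'$. When $Q=M$, we use the suprema without $\mathbf P_Q$.

\emph{Step 2: freezing the profiles.} Split $J$ into $O(1/\tau)$ equal
intervals of length at most $\tau$, and bisect them repeatedly. At each
generation, freeze $f$ and $f'$ at the left endpoints and sum the forms
$\Xi_{J'}$. By continuity of $f$ and $f'$, these sums converge to the form that
we want to estimate.

The difference of two consecutive generations is a sum over $O(1/t)$ intervals
of length $t\le\tau$. In each term, one argument is an increment of $f$ or $f'$
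over a time at most $t$. Since $r_M\le r_L$, Lemmas \ref{incr} and
\ref{bilinear} and Step 1 show that the norm of this difference is
\[
 \prec\ell_MM^{-\kappa/4}\big(r_L(t)^2B_MB_L\big)^{1/2}.
\]
Now
\[
 r_L(t)^2B_MB_L\lesssim(tB_M)\,(tB_L+L^{-1/2}B_L).
\]
Clearly $L^{-1/2}B_L\le1$. If $Q\le L^{1/2}$, then $tB_L\le2$. Otherwise
$\tau\le L^{-1/2}$, and $tB_L\le1$. Finally $\tau Q\le M^{1/2}$, so that
$tB_M\lesssim\min(1,tM^{1/2})$. Summing over all generations gives a total error
$\prec\ell_MM^{-\kappa/4}$.

It remains to estimate the first generation. By Lemma \ref{transfer}, it
suffices to prove
\begin{equation}\label{frozen}
 \|\Xi_{J'}(\phi,\phi')\|\prec\ell_{M\jb\nu}\,\tau M^{-\kappa/2},
 \qquad |J'|\le\tau,
\end{equation}
when $\phi$ is a frequency piece of $\xi$ and $\phi'$ is one of $\xi$ or $\xi'$.
Put $R=C_0M\jb\nu$, with $C_0$ large. Split the test function in slot $p$ at
frequency $R^{30}$.

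\emph{Step 3: the range $|k_p|\le R^{30}$.} We apply Lemma \ref{tensor}. Its
hypothesis holds because $k_j\ne k_l$ on $\Sc$ when the parities differ. The
entries of the tensor are
$\lesssim M^{-\kappa/2}(ML)^{-3/4}\K_\tau(\Omega-\nu)$. On its support,
$\jb{m_{jp}}$ and $\jb{m_{jq}}$ are $\gtrsim Q$. We omit the factors
$M^{-\kappa/2}$ and $\ell_M$ below.

For the splitting $k_jk_p\to k_lk_q$, Schur's test and \eqref{two} bound the
square of the norm by
\[
 M^{-1/2}\Big(\tau+\frac{M^{1/2}}Q\Big)\cdot
 L^{-1/2}\Big(\tau+\frac{\max(Q,L)^{1/2}}Q\Big)\lesssim\tau^2 .
\]
Here we used $\tau\ge Q^{-1}$, and also $\tau\ge Q^{-1/2}$ when $Q\ge L$.

For the splitting $k_p\to k_jk_lk_q$, the index $k_p$ is determined by the other
three. So the square of the norm is the supremum over $k_p$ of the sum of the
squares of the entries. Use $\K_\tau^2\le\tau\K_\tau$, and sum over $k_j$ by
\eqref{two}. The relevant transfer is $m_{lp}=\pm m_{jq}$, and
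$\sum_{k_l}\jb{m_{lp}}^{-1}\lesssim L^2/\max(Q,L)$. Since $\tau\ge M^{-1/2}$, we
obtain
\[
 (ML)^{-3/2}\,\tau\Big(ML^2\tau+\frac{M^{3/2}L^2}{\max(Q,L)}\Big)\lesssim\tau^2 .
\]
The other two splittings follow by exchanging $p$ and $q$. This proves
\eqref{frozen} in this range.

\emph{Step 4: the range $|k_p|>R^{30}$.} Here $Q=M$, and the restrictions of
Step 1 are void or impossible. If $p$ and $q$ have the same parity, then
$|\Omega-\nu|\ge R^{30}$. The norm is then
$\lesssim R^{-30}\|\phi_k\|_{\ell^1}\|\phi'_k\|_{\ell^1}$, which is more than
enough.

Suppose that the parities differ, and put $m=m_{jl}\ne0$. By orthogonality we
may restrict $k_p$ to a square of side $M$, with center $k_0$. Then
\[
 \Omega-\nu=\pm\nabla\omega(k_0)\cdot m+O(R^2),\qquad
 |\nabla\omega(k_0)|\gtrsim R^{15}.
\]
The vectors $|m|\le2M$ with $|\nabla\omega(k_0)\cdot m|\le R^{10}$ lie on a
single line $\mathbb L$ through the origin. Indeed, two independent ones would
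force $|\nabla\omega(k_0)|\lesssim R^{11}$. The terms with $m\notin\mathbb L$
contribute $\lesssim R^{-10}\|\phi_k\|_{\ell^1}\|\phi'_k\|_{\ell^1}$, which is
negligible.

The other terms contribute at most
$\int_{J'}\|V_{\mathbb L}(s)\|_{L^\infty}ds$. Here $V_{\mathbb L}(s)$ is the
part of $S(s)\phi\cdot\overline{S(s)\phi'}$ with frequencies in
$\mathbb L\setminus\{0\}$. At each point, its second moment is
$\lesssim M\cdot M^{-\alpha}L^{2-\alpha}\le M^{-2\kappa}$. There are $O(M^2)$
possible lines, so
$\max_{\mathbb L}\|V_{\mathbb L}(s)\|_{L^\infty}\prec\ell_MM^{-\kappa}$. This
bound is uniform in $k_0$, and completes the proof of \eqref{frozen} and
\eqref{Tnu}.

\emph{Step 5: interpolation.} Let $b_1>\frac12$. Write the test functions as
Fourier integrals in time. The norm of the form on
$H^{b_1}(\R;L^2)\times H^{b_1}(\R;L^2)$ is then at most
\[
 C\Big(\iint\jb{\nu_1}^{-2b_1}\jb{\nu_2}^{-2b_1}
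 \mathcal T(\pm\nu_1\pm\nu_2)^2\,d\nu_1d\nu_2\Big)^{1/2}\prec\ell_MM^{-10\delta}.
\]
On $L^2_{t,x}\times L^2_{t,x}$ the norm is $\prec M^C$, by \eqref{trivial} and
\eqref{aH}. Choose $0<\vartheta\le\delta$ so small that
$\vartheta(C+10\delta)\le\delta$. Then choose $b_1$ so close to $\frac12$ that
$b=(1-\vartheta)b_1$ satisfies $0<1-2b\le\delta$. Interpolation gives the bound
$\prec\ell_MM^{-9\delta}$ on $H^b\times H^b$. The maximum in the definition of
$\Gamma_{M,J}$ costs another factor $\ell_M$.
\end{proof}

\subsection{The forcing term}

\begin{lem}\label{picard}
For $|J|\le1$,
\[
 \mathcal G(\xi,\xi'):=\|\F(\xi,\xi,\xi')\|_{X_J^{\delta,-b}}
 +N^\delta\|\F^\Delta(\xi,\xi,\xi')\|_{X_J^{0,-b}}\prec1 .
\]
\end{lem}

\begin{proof}
Consider the terms in $\Sc$ whose largest input has size $M$. They are Wick
ordered, and $|\Omega|\lesssim M^2$. We have
$\|\mathbf 1_Je^{-it\Omega}\|_{H^{-b}}^2\lesssim\jb\Omega^{-2b}$. By Lemma
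\ref{four}, the second moment of their $X_J^{\delta,-b}$ norm is
\[
 \lesssim M^{2\delta}\sum\frac{\jb\Omega^{-2b}}{\lambda_{k_1}\lambda_{k_2}\lambda_{k_3}}
 \lesssim\ell_MM^{2\delta+2(1-2b)-\kappa}\lesssim M^{-30\delta}.
\]
The diagonal terms of size $M$ give $O(M^{2+2\delta-3\alpha})$. Only
$M\gtrsim N$ occurs in $\F^\Delta$. Sum over $M$ and use hypercontractivity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{forcing}]
By \eqref{aH}, the norm in question is $\prec N^C$. So it suffices to show that
it is $O(N^{-\delta/2})$ $N$-certainly, for large $N$. Put
\[
 J=[0,N^{-\delta/20}],\qquad R=|J|^{-(1-2b)/2}.
\]
Then $R$ is a small positive power of $N$, and $|J|^{1-2b}R=1/R$. We will prove
that, $N$-certainly,
\begin{equation}\label{short}
 \|\F^\Delta(a,a,a)\|_{X_J^{0,-b}}\lesssim N^{-\delta}R .
\end{equation}
By Lemma \ref{transfer}, the same then holds on any translate of $J$. Covering
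$I$ by $O(N^{\delta/20})$ translates gives the result.

\emph{Step 1: rotation of the data.} For $\varphi\in[0,2\pi]$, put
\[
 \xi_\varphi=\xi\cos\varphi+\xi'\sin\varphi,\qquad
 \xi'_\varphi=\partial_\varphi\xi_\varphi .
\]
For each $\varphi$, the pair $(\xi_\varphi,\xi'_\varphi)$ has law
$\mu\otimes\mu$. Let $a_\varphi$ solve \eqref{profile} with data $\xi_\varphi$,
and put
\[
 z_\varphi=a_\varphi-\xi_\varphi,\qquad \zeta_\varphi=\partial_\varphi z_\varphi,
 \qquad e_\varphi=\F^\Delta(a_\varphi,a_\varphi,a_\varphi).
\]
Since the equation is odd,
\begin{equation}\label{odd}
 z_{\varphi+\pi}=-z_\varphi,\qquad e_{\varphi+\pi}=-e_\varphi .
\end{equation}
We drop the subscript $\varphi$. Then $\zeta(0)=0$ and
$\dot\zeta=3\F(a,a,\zeta+\xi')$. By symmetry and trilinearity,
\begin{equation}\label{zeta}
 \dot\zeta=3\F(a,a,\zeta)+3\F(\xi,\xi,\xi')+3\F(a+\xi,\xi',z).
\end{equation}
The derivative $\partial_\varphi e$ is given by the right side of \eqref{zeta},
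with $\F^\Delta$ in place of $\F$.

\emph{Step 2: the good event.} Write
\[
 \Gamma(\varphi)=\Gamma_J(a,a),\qquad
 \Gamma^*(\varphi)=\Gamma_J(a,\xi')+\Gamma_J(\xi,\xi'),\qquad
 \mathcal G(\varphi)=\mathcal G(\xi,\xi').
\]
We claim that, $N$-certainly,
\begin{equation}\label{good}
 \sup_\varphi\Gamma(\varphi)\le R+1,\qquad
 \int_0^{2\pi}\big(\Gamma^*(\varphi)+\mathcal G(\varphi)\big)d\varphi\le R .
\end{equation}
The second bound, and the bound $\Gamma(0)\le R$, follow from Proposition
\ref{op} and Lemma \ref{picard}. Whenever $\Gamma(\varphi)\le R+1$, the
equation $\dot\zeta=3\F(a,a,\zeta+\Pi_{N'}\xi')$ and the estimates
\eqref{Duhamel}, \eqref{map1} give
$\|\partial_\varphi a\|_{C(J;H^{-2})}\lesssim N^3\|\xi'\|_{H^{-2}}$. If $\Gamma$
passes from $R$ to $R+1$, Lemma \ref{variation} therefore implies
\[
 1\lesssim N^3\int_0^{2\pi}\mathbf 1\{\Gamma(\varphi)\ge R\}\,
 A_\varphi\|\xi'_\varphi\|_{H^{-2}}\,d\varphi .
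\]
By Cauchy--Schwarz, the right side has expectation $O(e^{-N^c})$. This proves
the claim.

\emph{Step 3: closing the estimate.} Assume \eqref{good}. Write $\|\cdot\|$ for
the $X_J^{\delta,b}$ norm, and put $Z=\sup_\varphi\|z_\varphi\|$, which is
finite. Apply \eqref{Duhamel} and \eqref{map1} to \eqref{zeta}. The first term
is absorbed by the left side, and we obtain
\[
 \|\zeta_\varphi\|\lesssim|J|^{1-2b}\big(\mathcal G(\varphi)+\Gamma^*(\varphi)Z\big).
\]
By \eqref{odd},
\[
 2Z\le\int_0^{2\pi}\|\zeta_\varphi\|\,d\varphi\lesssim R^{-1}(1+Z).
\]
For large $N$, both $Z$ and the integral are thus at most $1$. Finally,
\eqref{odd} and \eqref{map2} give
\[
 2\|e_0\|_{X_J^{0,-b}}\le\int_0^\pi\|\partial_\varphi e\|_{X_J^{0,-b}}d\varphi
 \lesssim N^{-\delta}\int_0^\pi
 \big(\Gamma\|\zeta\|+\mathcal G+\Gamma^*Z\big)d\varphi\lesssim N^{-\delta}R .
\]
This is \eqref{short}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

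In this section the data $u_0$ have law $\mu$. Almost sure statements are
intersected over all integers $T$. We write
\[
 a^n(t)=S(-t)\Psi^n_tu_0,\qquad \Gamma^n(u_0)=\Gamma_I(a^n,a^n).
\]

\subsection{Convergence of the truncations}

\begin{lem}\label{compare}
For each dyadic $N$ there is a Borel set $E_N$ with
$\mu(E_N^c)\lesssim e^{-N^c}$ and the following property. Let $R\ge1$,
$N\ge N_0(R,T)$ and $u_0\in E_N$. Suppose that $\Gamma^N(u_0)\le R$ or
$\Gamma^{2N}(u_0)\le R$. Then, for all integers $N'\in[N,2N]$,
\[
 |\Gamma^{N'}(u_0)-\Gamma^N(u_0)|+\|a^{N'}-a^N\|_{C(I;L^2)}\le N^{-\delta/8}.
\]
\end{lem}

\begin{proof}
Let $a_\theta$ be the profile of \eqref{interp} with data $u_0$, and put
$e_\theta=\F^\Delta(a_\theta,a_\theta,a_\theta)$. Let $E_N$ be the set on which,
for every $N'$, Lemma \ref{variation} applies to this family and
\[
 \int_0^1A_\theta\|e_\theta\|_{X_I^{0,-b}}\,d\theta\le N^{-\delta/4}.
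\]
It holds $N$-certainly by Proposition \ref{forcing}. The derivative
$w=\partial_\theta a_\theta$ solves
\[
 \dot w=3\F(a_\theta,a_\theta,w)+e_\theta,\qquad w(0)=0 .
\]
Put $\Gamma(\theta)=\Gamma_I(a_\theta,a_\theta)$. By \eqref{linear} and Lemma
\ref{variation},
\[
 |\partial_\theta\Gamma|+\|w\|_{C(I;L^2)}\le
 2A_\theta\exp\big(C\Gamma(\theta)^C\big)\|e_\theta\|_{X_I^{0,-b}}.
\]
Suppose that $\Gamma\le R+1$ at one endpoint of $[0,1]$, and that
$2\exp(C(R+2)^C)\le N^{\delta/8}$. A continuity argument shows that
$\Gamma\le R+2$ on $[0,1]$, and integration gives the required bound. If it is
$\Gamma^{2N}$ that is known to be at most $R$, we first take $N'=2N$. This gives
$\Gamma^N\le R+1$, and we can then treat every $N'$.
\end{proof}

By Borel--Cantelli, almost every $u_0$ lies in $E_N$ for all large $N$. By
Proposition \ref{op} and Fatou's lemma, $\liminf_N\Gamma^N(u_0)<\infty$ almost
surely. We can thus start from a sufficiently large $N$ at which $\Gamma^N$ is
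close to this lower limit, and apply Lemma \ref{compare} inductively. It follows
that $\Gamma^n(u_0)$ converges, and that there is a path $a$ with
\[
 \|a^n-a\|_{C(I;L^2)}\lesssim_{u_0}n^{-\delta/8}.
\]
Put $\Psi_tu_0=S(t)a(t)$. The difference $a^{2N}-a^N$ has frequencies at most
$2N$. Hence
\begin{equation}\label{smoothing}
 \Psi_tu_0-S(t)u_0\in C(\R;H^{\delta_0}),\qquad \delta_0=\delta/16 .
\end{equation}

\subsection{The limit at fixed times}

Lemma \ref{transfer} extends to $\Psi_t$. For open subsets of $H^{-2}$ this is
Fatou's lemma, and the general case follows by outer regularity. We record four
consequences.

\emph{(a) The equation.} By \eqref{static} and Lemma \ref{transfer},
\[
 \|F_{n'}(\Psi^{n'}_tu_0)-F_n(\Psi^{n'}_tu_0)\|_{L^2(I;H^{-2})}\prec n^{-1/4}
 \qquad(n'\ge n),
\]
and the same holds with $\Psi_t$ in place of $\Psi^{n'}_t$. So $F_n(\Psi_tu_0)$
converges almost surely in $L^2(I;H^{-2})$. Its limit is also the limit in
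probability of $F_n(\Psi^n_tu_0)$. We may therefore pass to the limit in
\eqref{gauged}. In particular, $t\mapsto\Psi_tu_0$ is locally
$\frac12$-H\"older with values in $H^{-3}$.

\emph{(b) The mass.} By \eqref{static}, $X=\lim X_n$ exists almost surely. Fix
$t$. Conservation of mass gives
\[
 X_n(\Psi_t^{n'}u_0)-X_{n'}(u_0)=(X_n-X_{n'})(\Psi^{n'}_tu_0)\prec n^{-1/2}.
\]
Letting $n'\to\infty$, we get $X_n(\Psi_tu_0)-X(u_0)\prec n^{-1/2}$.

\emph{(c) The group law.} Fix $t$. By Lemma \ref{transfer},
\[
 \sup_{t'\in I}\|\Psi^{n'}_{t+t'}u_0-\Psi^n_{t'}\Psi_t^{n'}u_0\|_{H^{-2}}
 \longrightarrow0
\]
in probability as $n\to\infty$, uniformly in $n'\ge n$. Let $n'\to\infty$, using
the continuity of $\Psi^n$, and then let $n\to\infty$. We find that, almost
surely, $\Psi_{t'}\Psi_tu_0=\Psi_{t+t'}u_0$ for all $t'$.

\emph{(d) The linearized operator.} For each $M$, \eqref{trivial} gives
$\Gamma_{M,I}(a^n,a^n)\to\Gamma_{M,I}(a,a)$. Moreover,
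$M^{3\delta}\Gamma_{M,I}(a^n,a^n)<1$ holds $M$-certainly, uniformly in $n$.
Hence $\lim\Gamma^n(u_0)=\Gamma_I(a,a)<\infty$ almost surely. By (c), the
limiting profile with data $\Psi_tu_0$ is $S(t)a(t+\cdot)$. So, for fixed
$t\in I$, almost surely,
\[
 \lim_n\Gamma^n(\Psi_tu_0)=\Gamma_{I+t}(a,a)\le R(u_0):=C\,\Gamma_{2I}(a,a).
\]

\subsection{Group property}

We now remove the dependence of the null sets on $t$. Let
$\mathcal D_N=N^{-20}\Z\cap I$. These sets increase with $N$. For almost every
$u_0$, (c) and (d) hold at all points of $\bigcup_N\mathcal D_N$. By (b) and
Borel--Cantelli we may also assume that, for all large $N$, all
$t\in\mathcal D_N$ and all $n\in[N,2N]$,
\[
 \Psi_tu_0\in E_N,\qquad |X_n(\Psi_tu_0)-X(u_0)|\le N^{-1/4}.
\]
Fix such a $u_0$. Constants may now depend on it.

For $t\in\mathcal D_N$, the point $\Psi_tu_0$ lies in $E_{N''}$ for every dyadic
$N''\ge N$. Start from a scale at which $\Gamma^{N''}(\Psi_tu_0)\le R(u_0)+1$,
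and apply Lemma \ref{compare} downwards. For $N$ large, independently of
$t\in\mathcal D_N$, and for $n\in[N,2N]$, we obtain
\begin{equation}\label{grid}
 \Gamma^n(\Psi_tu_0)\lesssim1,\qquad
 \sup_{t'\in I}\|\Psi^n_{t'}\Psi_tu_0-\Psi_{t+t'}u_0\|_{L^2}\lesssim N^{-\delta/8}.
\end{equation}

Now move $t\in\mathcal D_N$ by at most $N^{-20}$. By the H\"older continuity in
(a), $\Pi_n\Psi_tu_0$ and $\Pi_n\Psi_{t+t'}u_0$ change by $O(N^{-7})$ in $L^2$.
Their norms are $O(N)$, so $X_n(\Psi_tu_0)$ changes by $O(N^{-6})$. Let
$\tilde a$ and $\tilde a+d$ be the low frequency profiles of \eqref{gauged}
issued from the old and the new data. As long as $\|d\|_{L^2}\le1$, Bernstein's
inequality gives
\[
 \dot d=3\F^n(\tilde a,\tilde a,d)+O_{L^2}\big(N^3\|d\|_{L^2}^2\big).
\]
By \eqref{linear}, \eqref{grid} and a continuity argument,
$\|d\|_{C(I;L^2)}\lesssim N^{-7}$. We have shown that, as $n\to\infty$,
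\begin{equation}\label{uniform}
 \sup_{t,t'\in I}\|\Pi_n(\Psi^n_{t'}\Psi_tu_0-\Psi_{t+t'}u_0)\|_{L^2}\to0,
 \qquad\sup_{t\in I}|X_n(\Psi_tu_0)-X(u_0)|\to0 .
\end{equation}

Define $\Sigma$ to be the set of $u_0\in\Hc$ for which there is a path
$u\in C(\R;\Hc)$, with $u(0)=u_0$, such that:
\begin{enumerate}
\item[(1)] $\Phi^n_{t'}u(t)\to u(t+t')$ in $\Hc$, locally uniformly in $(t,t')$;
\item[(2)] $X_n(u(t))$ converges, locally uniformly in $t$, to a constant
$X(u_0)$;
\item[(3)] $u$ has the properties (ii) and (v) of Theorem \ref{main}.
\end{enumerate}
The path is determined by (1) with $t=0$, as a limit of continuous functions of
$u_0$. So it is a Borel function of $u_0$, and $\Sigma$ is a Borel set.

For almost every $u_0$, the path $u(t)=e^{-2itX(u_0)}\Psi_tu_0$ satisfies
(1)--(3). This follows from \eqref{gauge}, \eqref{smoothing}, \eqref{uniform},
statement (a), and the identity $W_n=F_n+2X_n\Pi_n$. Hence
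$\mu(\Sigma)=\rho(\Sigma)=1$.

Conditions (1)--(3) are preserved by time translations and by constant phase
rotations of the path. Therefore $\Sigma$ is rotation invariant, $\Phi_t$ maps
$\Sigma$ to itself, and $\Phi_{t'}\Phi_t=\Phi_{t+t'}$ on $\Sigma$. This proves
(i), (ii), (iii) and (v).

\subsection{Invariance of the Gibbs measure}

Let $d\rho_n=Z_n^{-1}e^{-G_n}d\mu$. By Proposition \ref{Gibbs}, $\rho_n\to\rho$
in total variation. Let $h$ be bounded and continuous on $H^{-2}$. Invariance of
the finite dimensional Gibbs measure under \eqref{Galerkin} gives
\[
 \int h(\Phi^n_tu_0)\,d\rho_n=\int h(\Pi_nu_0)\,d\rho_n .
\]
Replace $\rho_n$ by $\rho$, with an error tending to zero, and use (i) and
dominated convergence. We get $\int h\circ\Phi_t\,d\rho=\int h\,d\rho$. This is
(iv), and the proof of Theorem \ref{main} is complete. \qed

\end{document}
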